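# Canonical Models of Locally Symmetric Varieties

Claude

*Autonomous unpublished manuscript*

A non-compact locally symmetric variety $X=D/\Gamma$ has many toroidal compactifications [SC], and each of these has many resolutions. The fundamental group of a resolution, studied in [Sa], is the same for all of them. If $X$ is of general type there is also one preferred model, the canonical model, which is the unique projective model with canonical singularities and ample canonical class. It has rarely been identified. Shepherd-Barron [SB] (see also [AS]) proved that for $\mathcal A_g$ with $g\ge12$ it is the perfect cone compactification, using Kummer varieties and the fact that the Picard number is $2$. Bakker and Tsimerman [BT1] treated smooth toroidal compactifications of ball quotients of dimension at least $6$, and [MY] lowers this to $4$. For other groups most work has concerned the Kodaira dimension or the singularities, as in [T], [Ts], [Ma], [G], [HM1] and [HM2].

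We show that Shepherd-Barron's theorem is a general fact about lattices. *If $D$ has rank at least $12$, then for every irreducible non-cocompact lattice $\Gamma\subset\operatorname{Aut}(D)^0$ the perfect cone compactification of $D/\Gamma$ is its canonical model.* There is no hypothesis on torsion or level, and the bound $12$ is sharp. The full statement, Theorem 3.4, also covers Hilbert modular varieties of degree at least $7$, quotients of the exceptional domain of type $E_7$, and quotients of Lie balls of even dimension at least $14$. It rests on a nefness theorem valid for all the arithmetic groups considered here (Theorem 2.2). We deduce a birational form of Mostow rigidity (Theorem 4.2): among these varieties, in rank at least $14$, the field of automorphic functions determines both $D$ and $\Gamma$.

The method is to modify the Bergman potential wherever $\Gamma$ contains a short unipotent element. For isolated cusps this is the idea of [BT1] and [BT2], which follow Hwang and To. In higher rank the neighbourhoods of the cusps overlap. We show, by a form of Shimizu's lemma [Sh], that the short elements at any one point lie in a single rational cone, and we then cut along all of them at once, in the manner of the Kähler cuts of [BGL]. We do not treat compact quotients, and for two families of domains we obtain the canonical model only when $\Gamma$ is neat.

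## 1. Short unipotent elements

Let $D$ be a bounded symmetric domain of dimension $n\ge2$, with compact dual $\check D$. Suppose that $G=\operatorname{Aut}(D)^0=\mathbf G(\mathbb R)^0$, where $\mathbf G$ is adjoint, $\mathbb Q$-simple and isotropic over $\mathbb Q$. Let $\Gamma\subset G\cap\mathbf G(\mathbb Q)$ be arithmetic and put $X=D/\Gamma$. In rank at least $2$, every irreducible non-cocompact lattice is of this kind, by Margulis's arithmeticity theorem.

We have $\mathbf G=\operatorname{Res}_{k/\mathbb Q}\mathbf H$ for a totally real field $k$ of degree $d$. There are no compact factors, so $D=\prod D_\sigma$, the product over the $d$ real places of $k$. Let $r_\sigma$ be the rank of $D_\sigma$, let $p$ be the dual Coxeter number of $\mathbf H$, and put
$$\kappa=pd .$$
The values of $p$ are as follows.

| $D_\sigma$ | $SU(a,b)$ | $SO^*(2m)$ | $Sp(2g,\mathbb R)$ | $SO(2,m)$ | $E_6$ | $E_7$ |
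|---|---|---|---|---|---|---|
| $p$ | $a+b$ | $2m-2$ | $g+1$ | $m$ | $12$ | $18$ |

In particular $\kappa\ge\operatorname{rank}D+1$.

We recall some structure theory from [SC], III.3–4, and [FK]. Let $F$ be a boundary component, proper in each factor, with parabolic subgroup $P(F)$. We regard the centre $U(F)$ of the unipotent radical as a subspace of $\mathfrak g=\operatorname{Lie}G$. It is a Euclidean Jordan algebra with open cone $C(F)$. There is a description
$$D=\{x\in D(F)\mid Y_F(x)\in C(F)\},\qquad D(F)=U(F)_{\mathbb C}\times V(F)\times F\subset\check D,$$
where $V(F)$ is a complex vector space and $\exp U(F)_{\mathbb C}$ acts by translation in the first factor. The map $Y_F$ is $P(F)^0$-equivariant and satisfies $Y_F(\exp(a+i\xi)x)=Y_F(x)+\xi$. Let $\Omega_F$ be the Euclidean holomorphic $n$-form on $D(F)$, and write the invariant volume form of $D$ as $e^{\psi_F}|\Omega_F|^2$.

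Suppose for a moment that $D$ is irreducible of rank $r$, with base point $o$, Cartan involution $\theta$ and Killing form $B$. There are commuting $\mathfrak{sl}_2$-triples $(e_j,h_j,f_j)$, $1\le j\le r$, belonging to long roots, with
$$\theta e_j=-f_j,\qquad B(e_j,f_j)=2p .$$
The $h_j$ span a maximal split subalgebra $\mathfrak a$. Let $\epsilon_j$ be the dual basis, and put $e_{-j}=-f_j$ and $\epsilon_{-j}=-\epsilon_j$. The boundary components fixed by $\exp\mathfrak a$ are the $F_I$, where $I\subset\{\pm1,\dots,\pm r\}$ is non-empty and $I\cap-I=\emptyset$. Here
$$U(F_I)=\sum_{i,j\in I}\mathfrak g_{\epsilon_i+\epsilon_j},$$
with Jordan frame $(e_j)_{j\in I}$ and unit $Y_{F_I}(o)=\sum_{j\in I}e_j$.

Returning to general $D$, let $z_x\in\mathfrak g$ be the element that fixes $x$ and acts as $i$ on $T_xD$. Put
$$H_x(u)=-B(z_x,u),\qquad \|u\|_x^2=-B(u,\theta_xu).$$
On the upper half-plane, the unit translation has $H_x=2/\operatorname{Im}x$.

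**Lemma 1.1.** *Let $x\in D$, $Y=Y_F(x)$ and $u,\xi\in\bar C(F)$.*

*(i) We have $H_x(u)=p\operatorname{tr}(Y^{-1}u)$. Hence $H_{\exp(i\xi)x}(u)\le H_x(u)$.*

*(ii) In each factor, $\|u_\sigma\|_x^2\le\frac2pH_x(u_\sigma)^2$.*

*(iii) The function $\psi_F$ is plurisubharmonic and invariant under $\exp U(F)$, and*
$$\psi_F(\exp(i\xi)x)=\psi_F(x)-p\log\frac{\det(Y+\xi)}{\det Y}.$$

*Proof:* We may assume that $D$ is irreducible. By equivariance we may check the formula in (i), and (ii), when $x=o$ and $F=F_I$. We have $z_o=\frac12\sum_{j=1}^r(e_j-f_j)+z'$, where $z'$ commutes with all the triples. So $H_o=p\operatorname{tr}$ on $U(F_I)$. The inequality in (i) holds because inversion reverses the order of a symmetric cone.

For (ii), the spectral theorem allows us to assume that $u=\sum a_je_j$ with $a_j\ge0$. Then $H_o(u)=p\sum a_j$ and $\|u\|_o^2=2p\sum a_j^2$.

The form $i\partial\bar\partial\psi_F$ is the Bergman form, and $\Omega_F$ is invariant under $\exp U(F)_{\mathbb C}$. So the derivative of $\psi_F$ along $\exp(itu)$ is the divergence of the vector field $Ju$ for the invariant volume. The divergence at $x$ is a linear form in $u\in\mathfrak g$, invariant under the stabiliser of $x$. On $z_x$ it takes the value $-2n=B(z_x,z_x)$, so it equals $-H_x$. Integrating and using (i) gives (iii). ∎

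Let $\mathcal N$ be the set of $u$ such that $\exp u\in\Gamma$ and $u\in C(F)$ for some rational $F$. If $w\in C(F)$ then $U(F)=(\operatorname{ad}w)^2\mathfrak g$, and $P(F)$ is the normaliser of $U(F)$. Thus $F$ is rational whenever $C(F)$ contains a rational point. In particular, for rational $F$, the set $\mathcal N\cap\bar C(F)$ consists of all the non-zero points of the lattice $U(F)_{\mathbb Z}=U(F)\cap\log\Gamma$ that lie in $\bar C(F)$.

We call $u$ and $u'$ *orthogonal* if $B(u_\sigma,u'_\sigma)=0$ for every $\sigma$.

**Lemma 1.2.** *A non-empty set of pairwise orthogonal elements of $\mathcal N$ lies in $\bar C(F)$ for a single rational $F$.*

*Proof:* Let $u\in C(F)$ and $u'\in C(F')$ be orthogonal. We claim that $u+u'\in C(F'')$ for some $F''$ whose closed cone contains $C(F)$ and $C(F')$.

We work in one factor. Two parabolic subgroups contain a common maximal split torus, so we may take $F=F_I$ and $F'=F_{I'}$. Suppose that $J=I\cap-I'$ is non-empty. Then $B(u,u')=B(u_J,u'_{-J})$, where $u_J\in C(F_J)$ and $u'_{-J}\in\theta C(F_J)$ are the Peirce projections. This is strictly negative, because $C(F_J)$ is self-dual for $-B(\,\cdot\,,\theta\,\cdot\,)$. So $J$ is empty, and $F''=F_{I\cup I'}$ proves the claim.

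By induction, the sum of any finite non-empty subset of our set lies in an open cone whose closure contains that subset. The cone is rational because the sum is. A finite subset for which the cone has the largest dimension gives the required $F$. ∎

The next statement is our form of Shimizu's lemma.

**Proposition 1.3.** *If $u,u'\in\mathcal N$ and $H_x(u)H_x(u')<\kappa^2$ for some $x\in D$, then $u$ and $u'$ are orthogonal.*

*Proof:* The numbers $\beta_\sigma=-B(u_\sigma,u'_\sigma)/2p$ are the conjugates of an element $\beta\in k$. We show first that $\beta$ is an algebraic integer.

Work in one factor, and consider all pairs $(v,v')$ of real elements, each lying in some $\bar C(F)$. The pairs that lie in the open cones of two opposite points of the Shilov boundary are dense among these. Such a pair is conjugate to
$$\Big(\sum e_j,\ -\sum\mu_jf_j\Big),\qquad \mu_j>0 .$$
To see this, move the two points to $F_{\{1,\dots,r\}}$ and its opposite, use the Levi subgroup to move $v$ to the unit, and diagonalise $\theta v'$.

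For this pair $-B(v,v')/2p=\sum\mu_j$. In the $j$-th copy of $SL_2$ the element $\exp v\exp v'$ has trace $2-\mu_j$. So $\mu_j=2-\lambda_j-\lambda_j^{-1}$, where $\lambda_j^{\pm2}$ are eigenvalues of $\operatorname{Ad}(\exp v\exp v')$. The $\mu_j$ are non-negative and their sum varies continuously, so by passing to a limit we get such an expression for every pair. For $(u_\sigma,u'_\sigma)$ the eigenvalues are algebraic integers, because $\Gamma$ preserves a lattice in $\mathfrak g$. Hence $\beta$ is integral.

By Lemma 1.1(ii) we have $|\beta_\sigma|\le H_x(u_\sigma)H_x(u'_\sigma)/p^2$. The inequality of the means gives
$$|N_{k/\mathbb Q}\beta|\le\Big(\frac{H_x(u)H_x(u')}{\kappa^2}\Big)^d<1,$$
so $\beta=0$. ∎

Fix $c$ with $0<c<\kappa$. The *short* elements at $x$ are those of
$$S_x=\{u\in\mathcal N\mid H_x(u)\le c\}.$$

**Corollary 1.4.** *The set $S_x$ is finite and lies in $\bar C(F)$ for some rational $F$. For $y$ near $x$ we have $S_y\subset S_x$.*

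*Proof:* By Lemma 1.1(ii) and the discreteness of $\Gamma$, only finitely many $u\in\mathcal N$ have $H_x(u)$ below any given bound. The same lemma shows that $H_y(u)/H_x(u)\to1$ as $y\to x$, uniformly in $u$. The rest follows from Proposition 1.3 and Lemma 1.2. ∎

## 2. The perfect cone compactification

For each rational $F$, take the convex hull of $\mathcal N\cap\bar C(F)$. The cones over its bounded faces form a $\Gamma$-admissible family of rational polyhedral decompositions, the perfect cone decomposition ([SC], II.5). Let $\ell$ be the homogeneous function that equals $1$ on those faces. It has the following properties.

- We have $\ell\ge1$ on $\mathcal N$.
- Each cone $\tau$ is generated by finitely many $u\in\mathcal N$ with $\ell(u)=1$.
- If $\tau\subset\bar C(F)$, there is a linear form $\nu$ on $U(F)$ with $\nu=\ell$ on $\tau$ and $\nu\ge1$ on $\mathcal N\cap\bar C(F)$. In particular $\nu\ge0$ on $\bar C(F)$.

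Let $\bar X$ be the resulting toroidal compactification. The function $\ell$ defines an effective $\mathbb Q$-Cartier divisor $\Delta$ whose support is the boundary. Let $L$ be the automorphic canonical $\mathbb Q$-line bundle, which is ample on the Baily–Borel compactification $X^*$. Tai's projectivity theorem ([SC], IV.2), applied to a neat normal subgroup $\Gamma_0$ of finite index, shows that $\bar X$ is projective and that $-\Delta$ is ample over $X^*$.

It is convenient to calculate on $\pi:Z\to\bar X$, where $Z$ is a smooth projective toroidal compactification of $D/\Gamma_0$ given by a refinement of the decomposition. A boundary point $P\in Z$ belongs to a cone with generators $n_1,\dots,n_l$, and $\sum n_j\in C(F)$ for some rational $F$. There are coordinates $(q_1,\dots,q_l,w)$ centred at $P$ in which the points off the boundary are represented by
$$\exp\Big(\sum z_jn_j\Big)x(w),\qquad q_j=e^{2\pi iz_j},\tag{1}$$
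with $x(w)\in D(F)$ holomorphic. Near $P$, the bundle $\pi^*L=K_Z+\partial Z$ is generated by $\Omega_F$ ([Mu], Proposition 3.4), and $\pi^*\Delta$ has the equation $s=\prod q_j^{\ell(n_j)}$.

We now construct the potential. For a finite set $S\subset\mathcal N\cap\bar C(F)$, and $Y=Y_F(x)$, put
$$\phi_S(x)=\min\Big\{p\log\frac{\det Y}{\det(Y-\xi)}-c\sum_{u\in S}t_u\ \Big|\ t_u\ge0,\ \ \xi=\sum t_uu,\ \ Y-\xi\in C(F)\Big\}.\tag{2}$$
The minimum is attained, since the $t_u$ are bounded and the logarithm tends to $+\infty$ as $Y-\xi$ approaches the boundary of the cone. It does not depend on $F$: the constraint says that $\exp(-i\xi)x\in D$, and the first term is $\int_0^1H_{\exp(-it\xi)x}(\xi)\,dt$. Using Corollary 1.4, we define
$$\phi(x)=\phi_{S_x}(x),\qquad\text{where }\phi_\emptyset=0 .$$

**Lemma 2.1.** *The function $\phi$ is $\Gamma$-invariant and locally bounded, and $\phi\le\phi_S$ for every $S$ as above. For every $F$, the function $\psi_F+\phi$ is plurisubharmonic.*

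*Proof:* Invariance is clear. Suppose that $t_u>0$ at a minimum in (2). Differentiating in $t_u$ gives $p\operatorname{tr}((Y-\xi)^{-1}u)=c$, so $H_x(u)\le c$ by Lemma 1.1(i). Hence
$$\phi_S(x)=\phi_{S\cap S_x}(x)\ge\phi(x),$$
with equality if $S\supset S_x$. By Corollary 1.4 we therefore have $\phi=\phi_{S_x}$ in a neighbourhood of $x$. In particular $\phi$ is locally bounded.

The functions $\psi_F$ differ by pluriharmonic functions. So it remains to show that $\psi_F+\phi_S$ is plurisubharmonic when $S\subset\bar C(F)$. Consider
$$(x,\zeta)\longmapsto\psi_F\Big(\exp\big(-\sum\zeta_uu\big)x\Big)-c\sum\operatorname{Im}\zeta_u$$
on the open set where $x\in D$, $\operatorname{Im}\zeta_u>0$ and $\exp(-\sum\zeta_uu)x\in D$. This set is pseudoconvex and has convex fibres over $D$. Both it and the function are invariant under real translation of $\zeta$, and the function is plurisubharmonic. By Kiselman's minimum principle [K], the infimum over $\zeta$ is plurisubharmonic in $x$. By Lemma 1.1(iii), that infimum is $\psi_F+\phi_S$. ∎

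**Theorem 2.2.** *For every $\Gamma$, the class $L-t\Delta$ on $\bar X$ is nef for $0\le t\le\kappa/4\pi$ and ample for $0<t<\kappa/4\pi$.*

*Proof:* Put $t=c/4\pi$. The functions
$$\chi=\psi_F+\phi-t\log|s|^2$$
are the local weights of a metric on $\pi^*(L-t\Delta)$ over $D/\Gamma_0$. They are plurisubharmonic and locally bounded there. We show that they extend across the boundary with Lelong number zero.

Take $P$ as in (1). Let $\tau\subset\bar C(F)$ be a perfect cone containing the $n_j$, and let $S\subset\mathcal N$ be a set of generators of $\tau$ on which $\ell=1$. Every interior point near $P$ is represented by $x=\exp(i\xi)x_0$, where $x_0$ lies in a fixed compact subset of $D$ and $\xi$ is a non-negative combination of the $n_j$. Moreover
$$\log|s|^2=-4\pi\ell(\xi)+O(1).$$
Write $\xi=\sum_{u\in S}t_uu$ with $t_u\ge0$, so that $\sum t_u=\ell(\xi)$. Then
$$\psi_F(x)+\phi(x)\le\psi_F(x)+\phi_S(x)\le\psi_F(x_0)-c\,\ell(\xi).$$
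So $\chi$ is bounded above near $P$ and extends as a plurisubharmonic function.

For the Lelong number, fix $\xi=\sum n_j$, and choose $x_0$ so that the ray $x_y=\exp(iy\xi)x_0$ tends to $P$ with $w=0$. Its distance from $P$ is $O(e^{-2\pi y})$. It is therefore enough to prove that
$$\chi(x_y)\ge-O(\log y).\tag{3}$$

Since $\xi\in C(F)$, Lemma 1.1(i) shows that $H_{x_y}(u)\to0$ for $u\in S$. So $S\subset S_{x_y}$ for all $y$ beyond some $y_0$. If $u\in S_{x_y}$ for such a $y$, then $u$ and $\xi$ lie in a common closed cone, by Corollary 1.4. By Lemma 1.1(i) again, $u$ remains short as $y$ increases. Thus the sets $S_{x_y}$ increase for $y\ge y_0$. Their union is pairwise orthogonal by Proposition 1.3, and so by Lemma 1.2 it lies in one cone $\bar C(F')$, which contains $\tau$.

Choose a linear form $\nu$ on $U(F')$ with $\nu=\ell$ on $\tau$ and $\nu\ge1$ on $\mathcal N\cap\bar C(F')$. Compute $\phi(x_y)$ from (2), using $F'$. The logarithmic term is non-negative, and
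$$\sum t_u\le\nu\Big(\sum t_uu\Big)\le\nu\big(Y_{F'}(x_0)+y\xi\big)=y\,\ell(\xi)+O(1).$$
Hence $\phi(x_y)\ge-cy\,\ell(\xi)-O(1)$. Also $-t\log|s|^2=cy\,\ell(\xi)+O(1)$, and $\psi_F(x_y)=O(\log y)$ by Lemma 1.1(iii). This proves (3).

On a projective manifold, a class that contains a closed positive current with no non-zero Lelong numbers is nef ([De], Corollary 6.4). So $L-t\Delta$ is nef, and we may let $c$ tend to $\kappa$. Finally, $L-\varepsilon\Delta$ is ample for small $\varepsilon>0$, because $-\Delta$ is ample over $X^*$. The rest follows by convexity. ∎

## 3. Arithmetic groups with torsion

If $\kappa\ge13$ then $L-\Delta$ is ample. To identify this class with $K_{\bar X}$, and to control the singularities, we follow Tai [T] in estimating ages. As in [HM2], we treat the interior and the boundary together.

Let $g\in\mathbf G(\mathbb C)$ have finite order and fix a point $b\in\check D$. Write its eigenvalues on $T_b\check D$ as $e^{2\pi ia_j}$ with $0\le a_j<1$, and put $\operatorname{age}_b(g)=\sum a_j$.

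In a simple factor, $g$ lies in a maximal torus that fixes $b$. For a suitable ordering, the weights on $T_b\check D$ form the set $\Psi$ of roots in which one particular simple root $\beta_0$ has coefficient $1$. We index the numbers $a_j$ by $\Psi$. In type $B$, which includes $C_2$, exactly one root in $\Psi$ is short, and we write $a_*$ for the corresponding number. Put
$$m_\sigma=r_\sigma\ \text{ in type }A,\qquad m_\sigma=p/2\ \text{ in all other types}.$$

**Lemma 3.1.** *Suppose that the component $g_\sigma$ has age less than $1$, and in type $B$ that $a_*<\frac12$. Then there is an $M_\sigma\ge0$ such that $g_\sigma$ has age at least $m_\sigma M_\sigma$ and every eigenvalue of $\operatorname{Ad}g_\sigma$ is $e^{2\pi ia}$ with $|a|\le M_\sigma$.*

*Proof:* Let $\alpha\ne\beta_0$ be a simple root. Call $(\beta,\beta+\alpha)$ an $\alpha$-edge if both roots lie in $\Psi$. For two disjoint $\alpha$-edges, the sums $a_{\beta+\alpha}+a_{\beta'}$ and $a_{\beta'+\alpha}+a_\beta$ are congruent modulo $1$ and lie in $[0,1)$. So they are equal.

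Two $\alpha$-edges can meet only in types $B$ and $C$. In type $C_g$ with $g\ge3$ there is then a third edge disjoint from both. In type $B$ the common vertex is the short root, and the same argument applies because $2a_*<1$. So in every case $a_{\beta+\alpha}-a_\beta$ depends only on $\alpha$.

Every root in $\Psi$ is joined to $\beta_0$ by edges. Hence $\beta\mapsto a_\beta$ extends to a real linear form $\eta$ on the root lattice, and $g_\sigma$ acts on each root space by $e^{2\pi i\eta}$. Applying the Weyl group of the Levi subgroup, we may assume that $\eta$ is dominant. Put $M_\sigma=\eta(\tilde\alpha)$, where $\tilde\alpha$ is the highest root.

The sum of the roots in $\Psi$ is $p\varpi$, where $\varpi$ is the fundamental weight of $\beta_0$. So the age is $p\,\eta(\varpi)$, and it is enough to check that $p\varpi-m_\sigma\tilde\alpha$ is a non-negative combination of simple roots. In type $A$ the least coefficient of $p\varpi$ is $r_\sigma$, and all coefficients of $\tilde\alpha$ are $1$. In the other types, with the notation of [Bo], the weight $2\varpi-\tilde\alpha$ is as follows.

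| type | $2\varpi-\tilde\alpha$ |
|---|---|
| $B_m$, or $D_m$ with $\varpi=\varpi_1$ | $\varepsilon_1-\varepsilon_2$ |
| $C_g$ | $2(\varepsilon_2+\dots+\varepsilon_g)$ |
| $D_m$ with $\varpi=\varpi_m$, $m\ge4$ | $\varepsilon_3+\dots+\varepsilon_m$ |
| $E_6$ | $\frac13(5\alpha_1+4\alpha_3+3\alpha_4+2\alpha_5+\alpha_6)$ |
| $E_7$ | $\alpha_2+\alpha_3+2(\alpha_4+\alpha_5+\alpha_6+\alpha_7)$ |

Each of these is a non-negative combination of simple roots. ∎

We say that $D$ is *excluded* in the following two cases:

(a) $D$ is irreducible of type $B$, that is, a Lie ball of odd dimension;

(b) $D$ is of type $A$, with $d\min r_\sigma\le5$ and $\operatorname{rank}D\le11$.

**Proposition 3.2.** *Suppose that $\kappa\ge13$ and that $D$ is not excluded. If $g\in\mathbf G(\mathbb Q)$ is a non-trivial element of finite order fixing $b\in\check D$, then $\operatorname{age}_b(g)\ge1$.*

*Proof:* We begin with an arithmetic observation. Let $h\in\mathbf G(\mathbb Q)$ be non-trivial and of finite order. Suppose that the eigenvalues of $\operatorname{Ad}h_\sigma$ are of the form $e^{2\pi ia}$ with $|a|\le M_\sigma$. Take an eigenvalue $\zeta\ne1$ on $\operatorname{Lie}\mathbf H$. Its conjugates over $\sigma$ are eigenvalues of $\operatorname{Ad}h_\sigma$, and the norm of $1-\zeta$ from $k(\zeta)$ to $\mathbb Q$ is a non-zero integer. Hence
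$$\prod_\sigma2\sin\big(\pi\min(M_\sigma,\tfrac12)\big)\ge1 .$$
By the inequality of the means and the concavity of the sine,
$$\sum M_\sigma\ge\frac d6,\qquad \prod M_\sigma\ge(2\pi)^{-d}.\tag{4}$$

Now suppose that $\operatorname{age}_b(g)<1$. Assume first that Lemma 3.1 applies in every factor, so that the age is at least $\sum m_\sigma M_\sigma$. Outside type $A$ this is at least $\kappa/12>1$, by (4). In type $A$ it is at least $d\min r_\sigma/6$, which settles the case $d\min r_\sigma\ge6$. If instead $\operatorname{rank}D\ge12$, we use
$$\sum r_\sigma M_\sigma\ge\frac d{2\pi}\Big(\prod r_\sigma\Big)^{1/d}.$$
This exceeds $1$ when $d\ge7$. For $d\le6$ we have $\prod r_\sigma\ge13-d$, and $d(13-d)^{1/d}\ge3\cdot10^{1/3}>2\pi$. Each case is a contradiction.

There remains type $B$ with $d\ge2$, and $a_*\ge\frac12$ in one factor. If $g^2=1$ then each factor contributes at least $\frac12$, so the age is at least $1$. Otherwise, in that factor multiply $g$ by the element of the torus that acts as $-1$ on the short root spaces and as $1$ on the long ones. This lowers the age by $\frac12$ and leaves $g^2$ unchanged. Lemma 3.1 now applies in every factor, and (4) applies to $h=g^2$ with the bounds $2M_\sigma$. The age of $g$ is then at least $\frac12+\frac\kappa{24}>1$, again a contradiction. ∎

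**Proposition 3.3.** *Suppose that $\Gamma$ is neat, or that the conclusion of Proposition 3.2 holds. Then $\bar X$ has canonical singularities and $K_{\bar X}=L-\Delta$. Moreover $\Delta$ is reduced, and $D\to X$ is unramified in codimension one.*

*Proof:* Let $E$ be a prime divisor on a resolution $W$ of $\bar X$. For $N$ sufficiently divisible, regard a local generator of $NL$ as a meromorphic $N$-canonical form $\omega$, and put
$$A(E)=1+\tfrac1N\operatorname{ord}_E\omega,\qquad \delta(E)=\operatorname{ord}_E\Delta\ge0 .$$
The main point is to prove that
$$A(E)+\delta(E)\ge1 .\tag{5}$$

Take coordinates $(v,v')$ on a polydisc at a general point of $E=\{v=0\}$, and write $v=e^{2\pi i\zeta}$. The complement of $E$ maps to the part of $X$ over which $D\to X$ is unramified. So it lifts to a map $f(\zeta,v')$ into $D$, with $f(\zeta+1,v')=\gamma f(\zeta,v')$ for some $\gamma\in\Gamma$.

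Let $e$ be the order of $\gamma$ in $\Gamma/\Gamma_0$. The induced map to $Z$ is holomorphic in $(v^{1/e},v')$, because a rational map from a normal variety to a projective one is regular in codimension one. If the origin goes to a boundary point, choose the lift $f$ in the form (1). Each $q_j$ is a unit times $v^{k_j/e}$ for some integer $k_j>0$, and we put $u=\frac1e\sum k_jn_j\in C(F)$. If the origin goes to an interior point, put $u=0$ and take any $F$. In both cases
$$\gamma^e=\exp(eu),\qquad \delta(E)=\ell(u),$$
and $\hat f=\exp(-\zeta u)f$ is a holomorphic function of $(v^{1/e},v')$ with values in $D(F)$.

The element $\gamma$ commutes with $u$. So $g=\gamma\exp(-u)\in\mathbf G(\mathbb Q)$ has finite order, and $\hat f(\zeta+1,v')=g\hat f(\zeta,v')$. In particular $g$ fixes the value $b$ of $\hat f$ at the origin. Choose coordinates $x_j$ centred at $b$ with $x_j\circ g=e^{2\pi ia_j}x_j$. Since $\Omega_F$ is invariant under $\exp U(F)_{\mathbb C}$, the form $f^*\Omega_F$ is $\frac{dv}v\wedge dv'$ times a unit times the determinant whose $j$-th row is
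$$\Big(\partial_\zeta(x_j\circ\hat f)+(ux_j)\circ\hat f,\ \ \partial_{v'}(x_j\circ\hat f)\Big).$$
Here $u$ is regarded as a holomorphic vector field, and it is $g$-invariant. The entries of this row are holomorphic in $(v^{1/e},v')$ and are multiplied by $e^{2\pi ia_j}$ under $\zeta\mapsto\zeta+1$. So they are divisible by $v^{a_j}$, and
$$A(E)\ge\operatorname{age}_b(g)\ge0 .$$

If $g\ne1$, which cannot happen when $\Gamma$ is neat, then $A(E)\ge1$ by hypothesis. If $g=1$ and $u\ne0$, then $u\in\mathcal N$ and $\delta(E)=\ell(u)\ge1$. If $\gamma=1$, then $f$ is holomorphic in $(v,v')$ and $A(E)\ge1$. This proves (5).

Now let $E$ be a divisor of $\bar X$ itself. It is the image of a divisor $E'$ in $D$ or in the partial compactification of some $D/U(F)_{\mathbb Z}$. Let $e_E$ be the ramification index. Along $E'$ the pair $(A,\delta)$ is $(1,0)$ in the first case and $(0,1)$ in the second, since the rays of the decomposition are generated by points with $\ell=1$. Hence $A(E)+\delta(E)=1/e_E$, and (5) forces $e_E=1$.

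It follows that $\Delta$ is reduced and that $K_{\bar X}=L-\Delta$. The discrepancy of any divisor $E$ on $W$ is then $A(E)+\delta(E)-1$, which is non-negative by (5). ∎

We summarise as follows.

**Theorem 3.4.** *Suppose that $\kappa\ge13$, and either that $D$ is not excluded or that $\Gamma$ is neat. Then $\bar X$ has canonical singularities and $K_{\bar X}$ is ample, so $\bar X$ is the canonical model of $X$. In particular this holds for every irreducible non-cocompact lattice in $\operatorname{Aut}(D)^0$ if $\operatorname{rank}D\ge12$.*

*Proof:* By Propositions 3.2 and 3.3, the singularities are canonical and $K_{\bar X}=L-\Delta$. This class is ample by Theorem 2.2, since $13>4\pi$. A domain of rank at least $12$ has $\kappa\ge13$ and is not excluded. ∎

*Remark.* It follows that $X$ is of general type. In many cases that was known, sometimes with better bounds: see [T], [Ts], [Ma] and [HM2]. Since canonical singularities are log terminal, resolving them does not change the fundamental group [Tk]. So the group studied in [Sa] is $\pi_1(\bar X)$ in these cases.

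## 4. Birational maps

Freitag [Fr] studied the automorphisms of the function fields of Hilbert modular varieties of sufficiently high level. Theorem 3.4 lets us dispense with the level. We need to recognise the boundary inside the canonical model, and we do this by showing that a divisor which meets $X$ cannot have a very negative normal bundle.

**Lemma 4.1.** *Let $\Gamma$ be as in Theorem 3.4. Let $\Theta$ be an effective $\mathbb Q$-Cartier divisor on $\bar X$, and let $E$ be a component of multiplicity one that meets $X$. Then every irreducible curve $C\subset E$ through a general point of $E$ satisfies*
$$-\Theta\cdot C\le\frac2\kappa\,L\cdot C .$$

*Proof:* The map $\pi$ is étale over the general point of $E$. Let $\tilde E\subset Z$ be a divisor over $E$, and let $\tilde C\subset\tilde E$ be a curve over $C$. The divisor $\pi^*\Theta-\tilde E$ is effective and does not contain $\tilde C$. So it is enough to show that $-\tilde E\cdot\tilde C\le\frac2\kappa\pi^*L\cdot\tilde C$.

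The bundle $\Omega^1_Z(\log\partial Z)$ is the direct sum of the canonical extensions $\mathcal E_\sigma$ of the cotangent bundles of the factors, and their invariant metrics have logarithmic growth ([Mu], Theorem 3.1 and Proposition 3.4). Differentiating a local equation of $\tilde E$ gives maps
$$\mathcal O(-\tilde E)|_{\tilde E}\longrightarrow\mathcal E_\sigma|_{\tilde E}.$$
None of these is identically zero. Otherwise the preimage of $\tilde E$ in $D$ would be a closed hypersurface invariant under both $G_\sigma$ and $\Gamma_0$, whereas $G_\sigma\Gamma_0$ is dense in $G$. So on the normalisation of $\tilde C$, each $\mathcal E_\sigma$ has a line subbundle $\mathcal M_\sigma$ of degree at least $-\tilde E\cdot\tilde C$.

A tangent vector to $D_\sigma$ is conjugate to $\sum\lambda_jE_{\gamma_j}$, where the $\gamma_j\in\Psi$ are strongly orthogonal long roots. The curvature of $\mathcal E_\sigma$ in that direction has the eigenvalues $\sum_j|\lambda_j|^2\langle\beta,\gamma_j^\vee\rangle$, for $\beta\in\Psi$. These are at most $2\sum|\lambda_j|^2$, and their sum is $p\sum|\lambda_j|^2$.

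Curvature decreases in subbundles. So $(\det\mathcal E_\sigma)^2\otimes\mathcal M_\sigma^{-p}$ has semipositive curvature away from the boundary. Its local weights are $O(\log|\log|q||)$ in a local parameter $q$ at a boundary point, so they extend as subharmonic functions. Hence $\deg\mathcal M_\sigma\le\frac2p\deg\mathcal E_\sigma$. Finally $\sum\deg\mathcal E_\sigma=\pi^*L\cdot\tilde C$, and we choose the $\sigma$ of least degree. ∎

**Theorem 4.2.** *Let $X=D/\Gamma$ and $X'=D'/\Gamma'$ satisfy the hypotheses of Theorem 3.4, with $\kappa,\kappa'\ge15$. This holds, for instance, if both domains have rank at least $14$. Then every birational map $X\dashrightarrow X'$ is induced by a biholomorphism $D\to D'$ that conjugates $\Gamma$ to $\Gamma'$. In particular*
$$\operatorname{Bir}(X)=N_{\operatorname{Aut}(D)}(\Gamma)/\Gamma .$$

*Proof:* The map induces an isomorphism of canonical models, which we use to identify $\bar X$ with $\bar X'$. Then $K=L-\Delta=L'-\Delta'$.

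Suppose that a component $E$ of $\Delta$ meets $X'$. The boundary of $X^*$ has codimension at least $2$, so through a general point of $E$ there is a curve $C\subset E$ with $L\cdot C=0$. This curve meets $X'$, so $L'\cdot C>0$. Apply Theorem 2.2 and Lemma 4.1 to $X'$, with $\Theta=\Delta$. We get
$$\Big(1-\frac{4\pi}{\kappa'}\Big)L'\cdot C\ \le\ K\cdot C\ =\ -\Delta\cdot C\ \le\ \frac2{\kappa'}\,L'\cdot C .$$
Thus $\kappa'\le4\pi+2<15$, a contradiction. By symmetry $\Delta=\Delta'$, so the map is an isomorphism $X\to X'$.

Since $D\to X$ is unramified in codimension one, purity of the branch locus shows that it is unramified over $X_{\rm reg}$. The preimage of $X_{\rm reg}$ is the complement in $D$ of an analytic set of codimension at least $2$. As in [Sa], it is simply connected, so it is the universal cover of $X_{\rm reg}$, with group $\Gamma$. The same holds for $X'$. The isomorphism lifts to these covers and conjugates $\Gamma$ to $\Gamma'$. The lift and its inverse extend by the Riemann extension theorem, and they take values in $D'$ and $D$ because these domains are convex. ∎

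## 5. Examples

Theorem 3.4 identifies the canonical model of every non-compact irreducible arithmetic quotient, by a subgroup of $\operatorname{Aut}(D)^0$, of each of the following domains.

- Products $\mathbb H_g^d$ of Siegel upper half-spaces with $d(g+1)\ge13$. This covers Hilbert modular varieties of degree at least $7$, and moduli spaces of abelian varieties of dimension at least $12$ with any polarisation and level structure.
- The domains of $SU(a,b)$ with $a,b\ge6$ and $a+b\ge13$.
- The domains of $SO^*(2m)$ with $m\ge8$.
- Lie balls of even dimension at least $14$.
- The $27$-dimensional exceptional domain, and products of two or more copies of either exceptional domain.

The bound on $\kappa$ cannot be improved.

**Proposition 5.1.** *Let $\Gamma=PSL(2,\mathcal O_k)$ with $d\ge2$, or $\Gamma=PSp(2g,\mathbb Z)$ with $g\ge2$. Then $\bar X$ contains a curve on which $L-\frac\kappa{12}\Delta$ has degree zero. In particular $L-\Delta$ is not ample if $\kappa\le12$.*

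*Proof:* For $\mathcal A_g$ this is the curve of products of a varying elliptic curve with a fixed abelian variety, as in [SB]. In the Hilbert case, take the image of the diagonal. On the $j$-line, $L$ pulls back to the bundle of forms of weight $2d$, which has degree $2d/12=\kappa/12$. The divisor $\Delta$ pulls back to $\ell(1)$ times the cusp. Every totally positive integer of $k$ has trace at least $d$, so $\ell(1)=1$. ∎

So Theorem 3.4 fails for $\mathcal A_{11}$, which has rank $11$. The constant $4\pi=12.56\ldots$ in Theorem 2.2 cannot be replaced by anything less than $12$. We do not know whether $12$ always suffices.

*Remark.* The excluded domains can carry elements of small age. A reflection of an odd-dimensional Lie ball has age $\frac12$, and a complex reflection of order $6$ in $U(a,b)$ can have age $\min(a,b)/6$. We do not determine the canonical model in those cases. Theorem 2.2 still applies to them, and the last part of the proof of Proposition 3.3 shows that $L-\Delta=K_{\bar X}+\sum(1-1/e_E)E$. So this log canonical divisor is ample for every $\Gamma$ with $\kappa\ge13$. That includes the perfect cone compactifications of the moduli spaces of polarised K3 surfaces considered in [G], for which $\kappa=19$.
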